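\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\KL}{D_{\mathrm{KL}}}
\newcommand{\ent}{\mathsf h}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\F}{\mathcal F}
\newcommand{\FL}{\mathcal F_{\mathrm{Lip}}}

\title{Near-Optimal Bounds for Exact Value Zeroth-Order\\
Convex Optimization on Every Convex Body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many exact function values are needed to minimize a convex function over a
known convex body in $\R^d$, to within $\epsilon$ times its range? For general
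bodies, and even for the cube, the best published upper bound is Protasov's
$O(d^2\log d\log(1/\epsilon))$, while at constant accuracy the known lower bounds
are at most linear in $d$. The question was recently answered for the Euclidean
ball. We answer it, up to logarithmic factors, for \emph{every} convex body: the
randomized complexity is
\[
\widetilde\Theta\bigl(d\min\{d,\epsilon^{-2}\}\bigr),
\]
whatever the shape of the body. The same holds for Lipschitz convex functions on
the unit ball of any norm. With $m=\min\{d,\epsilon^{-2}\}$, the lower bound is
$\Omega(dm/\log m)$. It applies the posterior mean energy method of Zhang, Zhang,
Qi and Lin to a prior built from Milman's ellipsoid. The upper bound is a new
algorithm that uses $O(d\epsilon^{-2}\log^8(d/\epsilon))$ values. At constant
accuracy it saves a factor of nearly $d$, and it shows that on the cube function
values are as useful as gradients, up to logarithmic factors. Its analysis rests
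on a covering estimate for the barycenters of exponential tilts of a log-concave
measure.
\end{abstract}

\section{Introduction}

A classical model of convex optimization fixes a convex body $K\subset\R^d$ and
asks for a point at which an unknown convex function is within $\epsilon$ of its
minimum, with the range of the function normalized to one \cite{NY83}. The model
is affine invariant, and it contains Lipschitz optimization over the unit ball of
every norm. With subgradients, $O(d\log(1/\epsilon))$ queries suffice on every
body. The true cost depends strongly on the body. On the $\ell_p$ ball it is
$\min\{d,\epsilon^{-\max\{2,p\}}\}$ up to logarithmic factors, so at constant
accuracy it ranges from $O(1)$ for the Euclidean ball to $\Theta(d)$ for the cube
\cite{NY83,BGP17}.

Much less is known when a query returns only the function value. Protasov
\cite{Pro96} showed that $O(d^2\log d\log(1/\epsilon))$ values suffice on every
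body. For the Euclidean ball, two-point methods use $O(d\epsilon^{-2})$ values
\cite{Sha17}. Kerger \cite{Ker26} and Zhang, Zhang, Qi and Lin \cite{ZZQL26}
recently proved lower bounds for the ball, and the latter authors showed that its
randomized complexity is $\widetilde\Theta(d\min\{d,\epsilon^{-2}\})$. This is $d$
times the first-order complexity. If the same factor were lost on every body, the
cube would need about $d^2$ values at constant accuracy, and Protasov's bound
would be nearly tight throughout. The lower bound known there is only linear in
$d$. This leads to the question studied here:
\begin{center}
\textbf{\textit{How does the number of function values needed depend on the shape
of the domain?}}
\end{center}

We prove that, up to logarithmic factors, it does not depend on the shape at all.
Let $T_\epsilon$ be the least number of exact values with which a randomized
algorithm finds an $\epsilon$-optimal point with probability at least $1/2$. For
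every convex body in sufficiently high dimension, and for
$d^{-1/2}\le\epsilon\le\epsilon_0$,
\[
c\,\frac{d}{\epsilon^2\log(1/\epsilon)}
\;\le\;T_\epsilon\;\le\;
C\,\frac{d\log^8 d}{\epsilon^2},
\]
where $c,C,\epsilon_0$ are universal. For $\epsilon\le d^{-1/2}$, every body
requires $\Omega(d^2/\log d)$ values, which nearly matches Protasov's bound. Thus
the cost of giving up gradients is not a fixed factor $d$. It is about $d$ on the
Euclidean ball, but only about $\min\{d,\epsilon^{-2}\}$ on the cube.

The lower bound uses the central idea of \cite{ZZQL26}. The objective contains the
maximum of $k$ random linear functions, and a good output must correlate with the
sum of their slopes. One exact value raises the energy of the posterior mean of
that sum only slightly, provided the slopes are independent and strongly
log-concave. Two obstacles arise outside Euclidean geometry. The slopes must lie
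in the polar of $K-K$, and a small Euclidean energy does not control a linear
function on a body with long spikes. We condition Gaussian slopes on the polar
body in Milman's position, which preserves strong log-concavity. We then add a
known penalty that makes the spikes useless.

The upper bound runs exponential weights over $K$. In coordinates where the
current weight distribution is isotropic, the set of possible gradients has only
logarithmic Gaussian width. About $s$ directional derivatives therefore determine
the gradient to accuracy $s^{-1/2}$. Using $s$ derivatives with probability about
$1/s$ gives a nearly unbiased gradient estimate of polylogarithmic expected cost
and variance. The difficulty is that the rare, expensive rounds take long steps,
and a log-concave distribution can have directions with exponential tails, along
which long steps are unstable. We prove that such directions are few in the sense
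of metric entropy. A second batch of measurements then removes the error along all
of them at once.

\subsection{Our Contributions}
\begin{itemize}
\item We prove the lower bound $\Omega(dm/\log m)$, $m=\min\{d,\epsilon^{-2}\}$,
on every convex body, with constants independent of the body. It was previously
known for the Euclidean ball.
\item We give an algorithm that uses $\widetilde O(d\epsilon^{-2})$ values on
every convex body. To our knowledge, no subquadratic bound at constant accuracy
has been published even for the cube.
\end{itemize}
These results concern query complexity. The algorithm uses nets of exponential
size, and we make no claim about its running time. We also leave the exact
logarithmic factors open.

\section{Related Work}

\paragraph{Zeroth-order optimization.}
The bounds of Protasov \cite{Pro96} and of Lee, Sidford and Vempala \cite{LSV18}
apply to general bodies and are quadratic in $d$ at every accuracy. Two-point
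methods achieve $\widetilde O(d\epsilon^{-2})$ in $\ell_p$ geometry for $p\le2$
\cite{DJWW15,Sha17,ACPT22}. For $p>2$, the Euclidean method costs
$d^{2-2/p}\epsilon^{-2}$, and mirror descent with full finite-difference gradients
costs about $d\epsilon^{-p}$. Neither beats $d^2$ on the cube. Compressed sensing
has been used to estimate gradients that are assumed sparse or compressible
\cite{WDBS18,CMYZ22}. We make no such assumption. Noisy values lead to a different
problem, with a higher dependence on dimension \cite{RH26,BJLR26}.

\paragraph{Lower bounds.}
The closest work is \cite{ZZQL26}. From it we take the maximum of random linear
functions, the transcript augmented by the active index, the martingale argument,
and the one-step selection inequality, which we use as a cited theorem. Kerger
\cite{Ker26} independently proved a nearly quadratic deterministic bound on the
ball at accuracy of order $d^{-1/2}$. Wu et al.\ \cite{Wu26} treat deterministic
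algorithms for smooth objectives, and Vempala \cite{Vem26} proves a nearly
quadratic bound for an unknown body with a membership oracle. These results
concern particular domains or families of domains. Bounds for local oracles
\cite{BGP17} cover the $\ell_p$ balls but do not exceed $O(d\log(1/\epsilon))$.

\paragraph{Ideas used from elsewhere.}
Exponential weights on a convex body is mirror descent with the entropic barrier
\cite{BE15}. Randomizing over accuracy levels is multilevel Monte Carlo debiasing
\cite{BG15,ACJJS21}. Our second measurement batch plays the role of CountSketch
\cite{CCF02}, and the finite-difference lemma follows an idea of \cite{LSV18}.
Volumetric lower bounds on random sums of vectors appear in \cite{GM04}. The
comparison of log-concave and Gaussian averages is due to Eldan and Lehec
\cite{EL14} in one direction and to Bizeul and Klartag \cite{BK25} in the other.
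Our covering estimate is a version, with logarithmic losses, of the Sudakov-type
statements studied in \cite{Lat14,MMP19}. We prove it in full, using the slicing
theorem \cite{KL25}.

\paragraph{Basic notation.}
We write $|\cdot|$ for the Euclidean norm, $B$ for its unit ball, $G$ for a
standard Gaussian vector, and $\ent$ for differential entropy. For a convex set
$A$, $A^\circ$ is its polar, $\|\cdot\|_A$ its gauge, and
$w(A)=\E\sup_{a\in A}\ip aG$ its Gaussian width. A law is \emph{isotropic} if it
has mean zero and identity covariance. The letters $c,C$ denote positive universal
constants that may change from line to line. The notations $\widetilde O$ and
$\widetilde\Theta$ hide powers of $\log(d/\epsilon)$. Labels (E1)--(E7) refer to
the results stated in Appendix~\ref{app:tools}.

\section{Problem Setup}

\subsection{Algorithms and Complexity Measures}

Let $K\subset\R^d$ be a compact convex set with nonempty interior, known to the
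algorithm, and put $D=K-K$. We consider two classes of continuous convex functions
on $K$:
\[
\F(K)=\Bigl\{f:\max_Kf-\min_Kf\le1\Bigr\},\qquad
\FL(K)=\bigl\{f:|f(x)-f(y)|\le\|x-y\|_D\bigr\}.
\]
Both are affine invariant, and $\FL(K)\subseteq\F(K)$.

A deterministic $T$-query algorithm chooses $x_1,\dots,x_T\in K$ and an output
$\widehat x\in K$. Each is a Borel function of the values $f(x_s)$ seen earlier. A
randomized algorithm may also use an independent seed. For a class $\F$, let
$T_\epsilon(\F)$ be the least $T$ for which some randomized $T$-query algorithm
satisfies
\[
\Pp\bigl(f(\widehat x)\le\min_Kf+\epsilon\bigr)\ge\tfrac12
\qquad\text{for every }f\in\F.
\]
Whenever we choose a point or a net below, we fix a Borel rule for the choice.

\subsection{The Hard Distribution}

\begin{lemma}[A position for the body]\label{lem:position}
There is a universal $\beta$ such that, after an affine change of variables,
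$0\in K$ and the sets $S=K\cap(-K)\cap B$ and $Q=D^\circ\cap B$ satisfy
\[
\vol(Q)\ge e^{-\beta d}\vol(B),\qquad \vol(S^\circ)\le e^{\beta d}\vol(B).
\]
\end{lemma}

\begin{proof}
By (E3), we can translate $K$ so that $K_0=K\cap(-K)$ has
$\vol(K_0)\ge2^{-d}\vol(K)\ge8^{-d}\vol(D)$. Next apply the linear map that puts
$D$ in Milman's position. For symmetric convex sets, the Brunn--Minkowski
inequality shows that $\vol(A\cap(x+A'))$ is largest at $x=0$. Since
$e^{\beta_0d}$ translates of $D^\circ$ cover $B$, we get
$\vol(Q)\ge e^{-\beta_0d}\vol(B)$. Since $e^{\beta_0d}$ translates of $B$ cover
$D\supseteq K_0$, we get
$\vol(S)\ge e^{-\beta_0d}\vol(K_0)\ge(8e^{\beta_0})^{-d}\vol(B)$. The Santal\'o
inequality now bounds $\vol(S^\circ)$.
\end{proof}

Fix this position and an integer $1\le k\le d/2$. Let $a_1,\dots,a_k$ be
independent, each with density proportional to $e^{-d|a|^2/2}\mathbf 1_Q(a)$. They
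have mean zero because $Q$ is symmetric. Define
\begin{equation}\label{eq:hard}
F_a(x)=\max_{i\le k}\ip{a_i}x,\qquad
f_a(x)=\tfrac12\Bigl(F_a(x)+\min_{y\in S}\|x-y\|_D\Bigr).
\end{equation}
Both summands are convex and $1$-Lipschitz for $\|\cdot\|_D$, the first because
$a_i\in D^\circ$. Hence $f_a\in\FL(K)$. The second summand is known to the
algorithm, so a query to $f_a$ is equivalent to a query to $F_a$.

\subsection{Yao's Reduction}

Suppose every deterministic $T$-query algorithm is $\epsilon$-optimal on $f_a$
with probability at most $1/4$. Averaging over the seed shows that every
randomized $T$-query algorithm succeeds with probability at most $1/4$ on some
fixed $f_a$. Thus $T_\epsilon(\FL(K))>T$ \cite{Yao77}.

\subsection{Known Upper Bounds for Comparison}

\begin{proposition}[Protasov \cite{Pro96}]\label{prop:protasov}
For every convex body $K\subset\R^d$ and $0<\epsilon<1/2$,
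$T_\epsilon(\F(K))\le Cd^2\log(d+1)\log(1/\epsilon)$.
\end{proposition}

This result is used only in Corollary~\ref{cor:high}.

\section{Main Results}

All constants in this section are universal. In particular, they do not depend on
$K$.

\begin{theorem}[Distributional lower bound]\label{thm:dist}
There are $\gamma,c>0$ and $d_0$ with the following property. Let $d\ge d_0$,
$1\le k\le d/2$ and $T\le c\,dk/\log(ek)$. On any convex body $K\subset\R^d$,
every deterministic $T$-query algorithm satisfies
\[
\Pp\Bigl(f_a(\widehat x)\le\min_Kf_a+\frac{\gamma}{4\sqrt k}\Bigr)\le\frac14.
\]
\end{theorem}

\begin{theorem}[Lower bound on every body]\label{thm:lower}
There are $c,\epsilon_0>0$ and $d_0$ such that, for $d\ge d_0$,
$0<\epsilon\le\epsilon_0$ and every convex body $K\subset\R^d$,
\[
T_\epsilon(\FL(K))\ge c\,\frac{d\min\{d,\epsilon^{-2}\}}{\log\min\{d,\epsilon^{-2}\}}.
\]
\end{theorem}

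\begin{theorem}[Upper bound on every body]\label{thm:upper}
For $d\ge2$, $0<\epsilon\le1/2$ and every convex body $K\subset\R^d$,
\[
T_\epsilon(\F(K))\le C\,\frac{d}{\epsilon^2}\log^8\frac d\epsilon.
\]
\end{theorem}

In the two corollaries, $d\ge d_0$ and $\epsilon\le\epsilon_0$. The symbol $\F$
stands for $\F(K)$, for $\FL(K)$, or for the $1$-Lipschitz convex functions on the
unit ball $K$ of an arbitrary norm on $\R^d$. The last class equals $2\FL(K)$,
because $D=2K$ in that case.

\begin{corollary}[Low-accuracy regime]\label{cor:low}
If $\epsilon\ge d^{-1/2}$, then
\[
c\,\frac{d}{\epsilon^2\log(1/\epsilon)}\le T_\epsilon(\F)\le C\,\frac{d\log^8d}{\epsilon^2}.
\]
\end{corollary}

\begin{corollary}[High-accuracy regime]\label{cor:high}
If $\epsilon\le d^{-1/2}$, then
\[
c\,\frac{d^2}{\log d}\le T_\epsilon(\F)\le Cd^2\log d\,\log\frac1\epsilon.
\]
\end{corollary}

\begin{table}[ht]
\centering\small
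\caption{Exact value complexity for $d^{-1/2}\le\epsilon\le\epsilon_0$, with
logarithmic factors omitted. The earlier lower bounds in the second and third rows
are those inherited from first-order oracles.}
\medskip
\begin{tabular}{lccc}
\toprule
Domain & Earlier lower bound & Earlier upper bound & This paper\\
\midrule
Euclidean ball & $d\epsilon^{-2}$ \cite{ZZQL26} & $d\epsilon^{-2}$ \cite{Sha17} & $d\epsilon^{-2}$\\
$\ell_p$ ball, $2<p<\infty$ & $\min\{d,\epsilon^{-p}\}$ \cite{BGP17}
 & $\min\{d\epsilon^{-p},\,d^{2-2/p}\epsilon^{-2},\,d^2\}$ & $d\epsilon^{-2}$\\
Cube & $d$ \cite{BGP17} & $d^2$ \cite{Pro96} & $d\epsilon^{-2}$\\
Any fixed convex body & --- & $d^2$ \cite{Pro96} & $d\epsilon^{-2}$\\
\bottomrule
\end{tabular}
\end{table}

\section{Proofs of the Main Lower Bounds}

The proof combines a geometric estimate with an information estimate. For a
deterministic algorithm run on $f_a$, let $Y_t=F_a(x_t)$, and let $I_t$ be the
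least index attaining this maximum. Let $\mathcal G_t$ be generated by
$(I_s,Y_s)_{s\le t}$. The output is $\mathcal G_T$-measurable.

\begin{lemma}[Negative optimum on the core]\label{lem:optimum}
There is a universal $\gamma>0$ such that, for $1\le k\le d/2$,
\[
\Pp\Bigl(\min_SF_a\le-\gamma/\sqrt k\Bigr)\ge1-2e^{-3d}.
\]
\end{lemma}

\begin{proposition}[Posterior energy]\label{prop:energy}
For every $\mathcal G_T$-measurable random vector $y\in B$,
\[
\E\Bigl\langle\sum_{i\le k}a_i,\,y\Bigr\rangle^2\le\frac{CT\log(ek)+k}{d}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
Let $\widehat y$ be a point of $S$ nearest to $\widehat x$ in $\|\cdot\|_D$. Since
$F_a$ is $1$-Lipschitz in that norm,
\[
F_a(\widehat y)\le F_a(\widehat x)+\|\widehat x-\widehat y\|_D=2f_a(\widehat x).
\]
Also $2\min_Kf_a\le\min_SF_a$. If the event of Lemma~\ref{lem:optimum} occurs and
the algorithm succeeds, then $F_a(\widehat y)\le-\gamma/(2\sqrt k)$. This forces
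$\ip{\sum_ia_i}{\widehat y}\le-\gamma\sqrt k/2$. As $\widehat y\in S\subseteq B$,
Proposition~\ref{prop:energy} and Markov's inequality bound the success
probability by
\[
2e^{-3d}+\frac4{\gamma^2}\Bigl(\frac{CT\log(ek)}{dk}+\frac1d\Bigr).
\]
This is at most $1/4$ when $c$ is small and $d_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $m=\min\{d,\epsilon^{-2}\}$, $c_1=\min\{1/2,\gamma^2/16\}$ and
$k=\lfloor c_1m\rfloor$. For large $d_0$ and small $\epsilon_0$ we have
$k\ge c_1m/2\ge1$. Moreover $k\le d/2$ and $\gamma/(4\sqrt k)\ge\epsilon$. Apply
Theorem~\ref{thm:dist} and Yao's reduction.
\end{proof}

\subsection{Adaptive Posterior Energy}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
We follow \cite{ZZQL26}, with their truncating ball replaced by a convex body. Put
$b_i=\sqrt d\,a_i$. Let $\mathcal P$ be the set of laws with density proportional
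to $e^{-|b|^2/2}$ on a nonempty compact convex set, relative to Lebesgue measure
on its affine hull. Point masses are included. We claim that, given
$\mathcal G_t$, the $b_i$ are almost surely independent with laws in $\mathcal P$.

This holds at $t=0$. Assume it at time $t-1$ and condition on $\mathcal G_{t-1}$,
which fixes the query $x_t$. Put $R_j=\ip{a_j}{x_t}$. Once we condition on
$R_i=r$, the event $I_t=i$ is the intersection of the events $R_j<r$ for $j<i$ and
$R_j\le r$ for $j>i$. Each involves one block. So, given $(I_t,Y_t)=(i,r)$, the
blocks remain independent. Block $i$ is conditioned on $R_i=r$. Every other block
is conditioned on its inequality, which has positive probability for almost every
observation.

If $R_j$ is constant on the support of block $j$, the conditioning leaves its law
unchanged. Otherwise $R_j$ has a density. The strict and weak inequalities then
agree almost surely, and both restrict the support to a closed halfspace. For the
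winning block, almost every observed hyperplane meets the relative interior of the
support, and Fubini's theorem identifies the conditional law as the Gaussian law
on the slice. In all cases the new law is in $\mathcal P$, which proves the claim.

Let $M_t=\E[\sum_ib_i\mid\mathcal G_t]$, a martingale with $M_0=0$. If $x_t=0$,
its increment at time $t$ vanishes. Otherwise the claim lets us apply the
selection inequality (E1), conditionally on $\mathcal G_{t-1}$, in the direction
$x_t/|x_t|$. Thus $\E|M_t-M_{t-1}|^2\le C\log(ek)$. Orthogonality of increments
gives $\E|M_T|^2\le CT\log(ek)$.

Given $\mathcal G_T$, the variable $\ip{\sum_ib_i}y$ has mean $\ip{M_T}y$. By the
claim and (E2), its conditional variance is at most $k$. Its second moment is
therefore at most $\E|M_T|^2+k$. Dividing by $d$ finishes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:optimum}}

Write $Ap=\sum_ip_ia_i$ for $p\in\R^k$. Since $S$ is symmetric, the minimax
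theorem gives
\begin{equation}\label{eq:minimax}
\min_SF_a=-\min\Bigl\{\|Ap\|_{S^\circ}:p\ge0,\ \sum_ip_i=1\Bigr\}.
\end{equation}
Every such $p$ has $|p|\ge k^{-1/2}$. It suffices to show that
$\|Ap\|_{S^\circ}\ge\gamma$ for all unit vectors $p$.

Since $Q\subseteq B$, the density of $a_1$ is at most
$e^{d/2}/\vol(Q)\le e^{(\beta+1/2)d}/\vol(B)$. Fix a unit vector $p$. The entropy
power inequality gives $\ent(Ap)\ge\ent(a_1)$. The vector $Ap$ is log-concave, so
by (E4) its density is at most $e^{d-\ent(Ap)}\le e^{(\beta+3/2)d}/\vol(B)$.
Lemma~\ref{lem:position} then yields
\begin{equation}\label{eq:smallball}
\Pp\bigl(\|Ap\|_{S^\circ}\le t\bigr)\le(C_1t)^d,\qquad C_1=e^{2\beta+3/2}.
\end{equation}

For unit vectors $p$ and $v$, (E2) gives $\Pp(\ip{Ap}v>4)\le e^{-8d}$. A union
bound over $1/4$-nets of the two spheres, of sizes at most $9^k$ and $9^d$, shows
that $\|A\|_{\rm op}\le8$ with probability at least $1-e^{-3d}$.

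For $t\le1$, take a $(t/16)$-net of the unit sphere of $\R^k$ with at most
$(48/t)^{d/2}$ points. By \eqref{eq:smallball}, all its points satisfy
$\|Ap\|_{S^\circ}>t$, except with probability $(C_1\sqrt{48t})^d$. This is at most
$e^{-3d}$ for a small universal $t$. Finally $\|\cdot\|_{S^\circ}\le|\cdot|$, so on
both events every unit $p$ has $\|Ap\|_{S^\circ}\ge t-8(t/16)=t/2$. Take
$\gamma=t/2$. \qed

\section{Proof of the Upper Bound}

Call a Borel function $y:\R^d\to\R$ a \emph{$\zeta$-oracle for $g$} if
$|y(u)-\ip gu|\le\zeta|u|$ for all $u$. The algorithm needs two subroutines. The
first builds such an oracle for a gradient from function values. The second
estimates the gradient from a limited number of oracle calls.

\begin{lemma}[Finite differences]\label{lem:fd}
Let $f$ be convex and $M$-Lipschitz on $x+[-2r,2r]^d$. Let $x'$ be uniform on
$x+[-r,r]^d$, and let $0<\tau\le r$. Except with probability
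$d^{3/2}M\tau/(r\zeta)$, the function
\[
y(u)=\frac{\|u\|_1}{\tau}\Bigl(f\bigl(x'+\tau u/\|u\|_1\bigr)-f(x')\Bigr),\qquad y(0)=0,
\]
is a $\zeta$-oracle for $\nabla f(x')$.
\end{lemma}

\begin{proposition}[Gradient recovery]\label{prop:recovery}
There is a universal $C_*\ge1$ with the following property. Let $X$ be isotropic,
log-concave and compactly supported in $\R^d$, and put
$\Lambda(\theta)=\log\E e^{\ip\theta X}$. Let $V\ni0$ be a compact convex set such
that $\ip vX\le2$ almost surely for all $v\in V$. Let $1\le s\le d$,
$0<\eta\le1$, $L\ge\log(ed)$ and $n=\lceil C_*sL^5\rceil$.

There is a randomized procedure that knows $V$ and the law of $X$, makes at most
$2n$ calls to a function $y$, and always returns some $\widehat g\in V$. If $y$ is
a $(ndL)^{-1}$-oracle for some $g\in V$, then with probability at least
$1-e^{-10L}$,
\[
\Lambda\bigl(\lambda(\widehat g-g)\bigr)\le\eta^2s\qquad\text{for all }|\lambda|\le8\eta s.
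\]
\end{proposition}

Under these hypotheses, $\ip vX$ is centered and at most $2$, so
$\E|\ip vX|\le4$. By (E4),
\begin{equation}\label{eq:radius}
|v|\le C\qquad\text{for all }v\in V.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
It suffices to reach error $C\epsilon$, for $\epsilon$ below a small universal
constant.

\paragraph{Normalization.}
Use John's position $B\subseteq K\subseteq dB$, and put $K'=(1-\epsilon)K$.
Convexity gives $\min_{K'}f\le\min_Kf+\epsilon$. Since
$K'+\epsilon B\subseteq K$, all subgradients at points of $K'+(\epsilon/2)B$ have
norm at most $2/\epsilon$. Set
\[
L=\log(d/\epsilon),\quad \eta=\epsilon/L,\quad
T_0=\lceil dL^2/\epsilon^2\rceil,\quad J=\lceil\log_2d\rceil,\quad
r=\epsilon^2/(8\sqrt d).
\]
Let $\pi_j=2^{-j-1}$ for $0\le j<J$, and $\pi_J=2^{-J}$. These probabilities sum
to one, and $J+1\le2L$. Choose $\zeta>0$ so small that
\[
4d^{3/2}\zeta\le\eta/8\qquad\text{and}\qquad
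d\zeta\le\bigl(\lceil C_*dL^5\rceil dL\bigr)^{-1}.
\]
Then choose $\tau$ so that the exceptional probability in Lemma~\ref{lem:fd}, with
$M=2/\epsilon$, is at most $e^{-10L}$. Both $\zeta$ and $\tau$ can be taken
polynomial in $\epsilon/d$.

\paragraph{The algorithm.}
Start with $\theta_1=0$. In round $t=1,\dots,T_0$, do the following.
\begin{enumerate}
\item Let $\mu_t$ have density proportional to $e^{\ip{\theta_t}x}$ on $K'$. Let
$x_t$ be its mean and $\Sigma_t$ its covariance. Put
\[
V_t=\bigl\{v:|v|\le2/\epsilon,\ \ip v{x-x_t}\le2\text{ for all }x\in K'\bigr\}.
\]
\item Draw $x_t'$ uniformly from $x_t+[-r,r]^d$ and query $f(x_t')$. Let $y$ be as
in Lemma~\ref{lem:fd}. Each call to $y$ costs one further query, at a point of
$K$.
\item Draw $j\in\{0,\dots,J\}$ with law $\pi$. Compute the estimates $g^{(j)}$ and
$g^{(j-1)}$ defined below, each with fresh randomness. Set
\[
\widehat g_t=\pi_j^{-1}\bigl(g^{(j)}-g^{(j-1)}\bigr),\qquad
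\theta_{t+1}=\theta_t-\eta\widehat g_t.
\]
\end{enumerate}
The output is $\widehat x=T_0^{-1}\sum_tx_t'$.

All the estimates lie in $V_t$. We set $g^{(-1)}=0$. For $0\le i<J$, apply
Proposition~\ref{prop:recovery} with $s=2^i$ to the vector
$\Sigma_t^{-1/2}(X-x_t)$, where $X\sim\mu_t$, the set $\Sigma_t^{1/2}V_t$, and the
function $u\mapsto y(\Sigma_t^{1/2}u)$. Multiply the result by $\Sigma_t^{-1/2}$ to
obtain $g^{(i)}$. Finally, $g^{(J)}$ is a point of $V_t$ whose coordinates are
within $\zeta$ of $y(e_1),\dots,y(e_d)$, or $0$ if there is no such point.

Computing $g^{(i)}$ takes at most $C2^iL^5$ queries. The expected cost of a round
is therefore at most $C\sum_j\pi_j2^jL^5\le CL^6$.

\paragraph{One round.}
Condition on the earlier rounds, and put
\[
\Psi_t(v)=\log\E_{X\sim\mu_t}e^{\ip v{X-x_t}}.
\]
Almost surely $g_t=\nabla f(x_t')$ exists. It belongs to $V_t$, because
$\ip{g_t}{x-x_t'}\le f(x)-f(x_t')\le1$ on $K'$ and
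$|\ip{g_t}{x_t'-x_t}|\le\epsilon/4$.

Suppose that $y$ is a $\zeta$-oracle for $g_t$. Since
$\|\Sigma_t^{1/2}\|_{\rm op}\le d$, the transformed function is a $d\zeta$-oracle
for $\Sigma_t^{1/2}g_t$. For each $0\le i<J$, Proposition~\ref{prop:recovery}
then gives, with probability at least $1-e^{-10L}$,
\begin{equation}\label{eq:level}
\Psi_t\bigl(\lambda(g^{(i)}-g_t)\bigr)\le\eta^22^i\qquad
\text{for all }|\lambda|\le8\eta2^i.
\end{equation}
At the top level we have $|g^{(J)}-g_t|\le2\sqrt d\,\zeta$, and hence
\begin{equation}\label{eq:top}
|\ip{g^{(J)}-g_t}{x-x'}|\le\eta/8\qquad\text{for all }x,x'\in K'.
\end{equation}
This implies \eqref{eq:level} for $i=J$. For the bottom level, \eqref{eq:radius}
gives $|\Sigma_t^{1/2}g_t|\le C$, so $\Psi_t(-4\eta g_t)\le C\eta^2$ by (E4).

Now $2\eta/\pi_j\le8\eta2^{j-1}$, with $2\eta/\pi_0=4\eta$. Given $j$, convexity of
$\Psi_t$ shows that, except with probability $3e^{-10L}$,
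\[
\Psi_t(-\eta\widehat g_t)
\le\tfrac12\Psi_t\Bigl(-\frac{2\eta}{\pi_j}(g^{(j)}-g_t)\Bigr)
+\tfrac12\Psi_t\Bigl(\frac{2\eta}{\pi_j}(g^{(j-1)}-g_t)\Bigr)
\le C\eta^22^j.
\]
On the exceptional event we use
$\Psi_t(-\eta\widehat g_t)\le2d\eta|\widehat g_t|\le8d\eta/(\epsilon\pi_j)$.
Averaging over $j$ gives
\begin{equation}\label{eq:stability}
\E\Psi_t(-\eta\widehat g_t)\le(J+1)\Bigl(C\eta^2+24e^{-10L}d\eta/\epsilon\Bigr)\le C\eta^2L.
\end{equation}

Given $x_t'$, the mean of $\widehat g_t$ telescopes to $g^{(J)}$. By
\eqref{eq:top}, for every fixed $z\in K'$,
\begin{equation}\label{eq:bias}
\bigl|\E\ip{\widehat g_t-g_t}{x_t-z}\bigr|\le\eta/8+8e^{-10L}d/\epsilon\le\epsilon.
\end{equation}

\paragraph{Summing over rounds.}
Let $\Phi(\theta)=\log\E_{X\sim\mu_1}e^{\ip\theta X}$. By the definition of
$\mu_t$,
\[
\Phi(\theta_{t+1})-\Phi(\theta_t)=-\eta\ip{\widehat g_t}{x_t}+\Psi_t(-\eta\widehat g_t).
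\]
Let $x^\circ$ minimize $f$ on $K'$. The set $(1-\epsilon)x^\circ+\epsilon K'$ has
$\mu_1$-measure $\epsilon^d$ and centroid $z=(1-\epsilon)x^\circ+\epsilon x_1$.
Jensen's inequality on this set gives $\Phi(\theta)\ge\ip\theta z-dL$ for all
$\theta$. Since $\Phi(0)=0$, we obtain
\[
\eta\sum_{t\le T_0}\ip{\widehat g_t}{x_t-z}\le dL+\sum_{t\le T_0}\Psi_t(-\eta\widehat g_t).
\]
Convexity gives $f(z)\le\min_Kf+2\epsilon$ and
$f(x_t')-f(z)\le\ip{g_t}{x_t-z}+\epsilon/4$. Taking expectations and using
\eqref{eq:stability} and \eqref{eq:bias},
\[
\E f(\widehat x)-\min_Kf\le\frac{dL}{\eta T_0}+C\eta L+4\epsilon\le C\epsilon.
\]

The expected number of queries is at most $CT_0L^6\le Cd\epsilon^{-2}L^8$. Stop the
algorithm if it exceeds four times this bound. Two applications of Markov's
inequality show that, with probability at least $1/2$, it is not stopped and its
error is at most $4C\epsilon$.
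\end{proof}

\subsection{Proof of Lemma~\ref{lem:fd}}

Let $\Delta_i=f(x'+\tau e_i)+f(x'-\tau e_i)-2f(x')\ge0$. Fix all coordinates of
$x'$ except the $i$th, and let $\varphi$ be the resulting function of one
variable, centered at $x_i$. The integral of $\Delta_i$ over $[-r,r]$ equals
\[
\int_{r-\tau}^{r}\bigl(\varphi(t+\tau)-\varphi(t)\bigr)\,dt
-\int_{-r-\tau}^{-r}\bigl(\varphi(t+\tau)-\varphi(t)\bigr)\,dt\le2M\tau^2.
\]
Hence $\E\sum_i\Delta_i\le dM\tau^2/r$. By Markov's inequality,
$\max_i\Delta_i\le\tau\zeta/\sqrt d$ outside an event of the stated probability.

Almost surely $f$ is differentiable at $x'$. The remainder
$R(v)=f(x'+v)-f(x')-\ip{\nabla f(x')}v$ is convex and nonnegative, and
$R(\tau e_i)+R(-\tau e_i)=\Delta_i$. Thus $0\le R\le\max_i\Delta_i$ on the
$\ell_1$ ball of radius $\tau$, which is the convex hull of the points
$\pm\tau e_i$. The error of $y(u)$ is at most
$\|u\|_1\zeta/\sqrt d\le\zeta|u|$. \qed

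\subsection{Proof of Proposition~\ref{prop:recovery}}

Let $\mu$ be the law of $X$, and let
$\Lambda^*(b)=\sup_\theta\{\ip\theta b-\Lambda(\theta)\}$. For $p>0$ define
\[
\mathcal B_p=\{b:\Lambda^*(b)\le p\}.
\]
We use standard facts about exponential families. The function $\Lambda^*$ is
convex and nonnegative, vanishes at $0$, and is finite exactly on the interior of
the support of $\mu$. Each $b$ in that interior is the mean of a tilt
$\nu\propto e^{\ip\theta x}\mu$, and $\Lambda^*(b)=\KL(\nu\|\mu)$. Convexity gives
$\mathcal B_p\subseteq(p/q)\mathcal B_q$ for $q\le p$. The exponential moment bound
in (E4) gives $\mathcal B_p\subseteq CpB$ for $p\ge1$.

The set $\mathcal B_p$ can have radius of order $p$. The next theorem says that
few balls of radius about $\sqrt p$ nevertheless cover it. Its proof is in
Section~\ref{sec:cover}.

\begin{theorem}[Covering the tilted means]\label{thm:cover}
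Let $\mu$ be isotropic, log-concave and compactly supported in $\R^d$. For $p\ge1$
put $N=12p\log(ep)$. Then $\mathcal B_p$ is covered by at most $e^N$ Euclidean
balls of radius $C\log(ed)\sqrt N$.
\end{theorem}

Put $p=\eta^2s\le d$. The constants below do not depend on $C_*$, which is chosen
last. Draw independent standard Gaussian vectors $u_1,\dots,u_{2n}$ and call $y$
on each. Write $\zeta=(ndL)^{-1}$. Except with probability $e^{-12L}$,
\begin{equation}\label{eq:chisq}
\frac1n\sum_{i\le2n}|u_i|^2\le CdL.
\end{equation}
If any feasibility problem below has no solution, the procedure returns $0$.

\paragraph{A Euclidean estimate.}
Choose $g'\in V$ with $|y(u_i)-\ip{g'}{u_i}|\le\zeta|u_i|$ for all $i\le n$. The
true $g$ is feasible. Lemma~\ref{lem:compare}, applied to the support function of
$V$, gives
\[
w(V)\le C\log(ed)\,\E\sup_{v\in V}\ip vX\le CL.
\]
Let $U$ have rows $u_1,\dots,u_n$. On \eqref{eq:chisq} we have
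$|U(g'-g)|\le2\zeta\sqrt{CndL}\le C$. Apply (E6) to $V-V$, using
\eqref{eq:radius}. Except with a further probability $e^{-12L}$,
\begin{equation}\label{eq:sigma}
|g'-g|\le\sigma:=C_1L/\sqrt n.
\end{equation}

If $p<1$, return $g'$. For $|\lambda|\le8\eta s$ we have
$|\lambda(g'-g)|\le8C_1\sqrt{p/C_*}$. When $C_*$ is large, (E4) gives
$\Lambda(\lambda(g'-g))\le p$, as required. From now on assume $p\ge1$.

\paragraph{Test vectors.}
Let $q_i=2^{-i}p$, and let $I$ be the index with $1\le q_I<2$. Then $I+1\le2L$.
Since $\mathcal B_p\subseteq2^i\mathcal B_{q_i}$, Theorem~\ref{thm:cover} provides,
for $0\le i\le I$, a finite set $\mathcal N_i$ with
\[
\log|\mathcal N_i|\le12q_iL,\qquad
\mathcal B_p\subseteq\mathcal N_i+r_iB,\qquad
r_i=C_2L^{3/2}p/\sqrt{q_i}.
\]
For large $C_2$, the inclusion also holds at $i=I+1$ with
$\mathcal N_{I+1}=\{0\}$. For $0\le i\le I$ put
\[
\mathcal T_i=\{v\in\mathcal N_i-\mathcal N_{i+1}:|v|\le3r_i\},\qquad
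\text{so that }\log|\mathcal T_i|\le24q_iL.
\]
Approximating $b\in\mathcal B_p$ in each net and telescoping gives
\begin{equation}\label{eq:chain}
b=b'+\sum_{i=0}^Iv_i,\qquad |b'|\le r_0,\quad v_i\in\mathcal T_i.
\end{equation}

\paragraph{Correction on the test vectors.}
Define
\[
\widetilde g=g'+\frac1n\sum_{i=n+1}^{2n}u_i\bigl(y(u_i)-\ip{g'}{u_i}\bigr).
\]
Then
\[
\widetilde g-g=\Bigl(\frac1n\sum_{i=n+1}^{2n}u_iu_i^\top-\mathrm{Id}\Bigr)(g-g')+e,
\]
where $|e|\le\zeta\cdot CdL\le C/n$ on \eqref{eq:chisq}. The second batch is
independent of $g'$. Condition on a value of $g'$ satisfying \eqref{eq:sigma}. For
each $v\in\mathcal T_i$, apply Bernstein's inequality (E6) with $t=40q_iL$, noting
that $t\le40n$. A union bound shows that, except with probability
$4Le^{-16L}\le e^{-12L}$, all $i$ and all $v\in\mathcal T_i$ satisfy
\[
|\ip{\widetilde g-g}v|\le Cr_i\sigma\sqrt{q_iL/n}+Cr_i/n\le\beta_*:=C_3L^3p/n.
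\]

Return any $\widehat g\in V$ such that $|\widehat g-g'|\le\sigma$ and
$|\ip{\widetilde g-\widehat g}v|\le\beta_*$ for all test vectors $v$. The three
exceptional events have total probability at most $e^{-10L}$. Outside them, $g$
itself is feasible. Hence $|\widehat g-g|\le2\sigma$, and
$|\ip{\widehat g-g}v|\le2\beta_*$ for all test vectors. By \eqref{eq:chain}, every
$b\in\mathcal B_p$ satisfies
\[
|\ip{\widehat g-g}b|\le2\sigma r_0+4L\beta_*
\le CL^{5/2}\sqrt{p/n}+CL^4p/n\le\eta/8.
\]
The last step uses $p=\eta^2s$, $n\ge C_*sL^5$ and a large $C_*$.

\paragraph{The exponential moment.}
Let $\theta=\lambda(\widehat g-g)$ with $|\lambda|\le8\eta s$. We have shown that
$\ip\theta b\le p$ on $\mathcal B_p$. If $\Lambda^*(b)=tp$ with $1<t<\infty$, then
$b/t\in\mathcal B_p$, and so $\ip\theta b\le\Lambda^*(b)$. Therefore
\[
\Lambda(\theta)=\sup_b\{\ip\theta b-\Lambda^*(b)\}\le p=\eta^2s.
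\tag*{\qed}
\]

\subsection{Proof of Theorem~\ref{thm:cover}}\label{sec:cover}

We show that $\mu$ gives substantial mass to a small neighborhood of each
$b\in\mathcal B_p$, in a suitable seminorm. The tilt with mean $b$ would witness
this if its covariance were bounded. Its covariance can be large, but only in few
directions, and log-concavity lets us contract those directions cheaply.

\begin{lemma}[Few inflated directions]\label{lem:few}
There is a universal $C_0$ with the following property. If $\mu$ is isotropic and
log-concave, $\nu$ is log-concave, and $\KL(\nu\|\mu)\le p$, then the covariance
of $\nu$ has at most $p$ eigenvalues larger than $C_0$.
\end{lemma}

\begin{proof}
Suppose there are $k\ge1$ such eigenvalues. Let $\rho$ and $\omega$ be the marginal
densities of $\mu$ and $\nu$ on the span of the corresponding eigenvectors. Both
are log-concave, and $\KL(\omega\|\rho)\le p$. Jensen's inequality gives
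\[
\log\int\sqrt\rho\ \ge\int\omega\log\frac{\sqrt\rho}{\omega}
=\tfrac12\ent(\omega)-\tfrac12\KL(\omega\|\rho).
\]
Integrating $\rho((x+x_0)/2)\ge\sqrt{\rho(x)\rho(x_0)}$ over $x$ shows that
$\int\sqrt\rho\le2^k(\sup\rho)^{-1/2}$. Since $\rho$ is isotropic,
$-\log\sup\rho\le\ent(\rho)\le\frac k2\log(2\pi e)$. Thus
$2\log\int\sqrt\rho\le Ck$. By the slicing theorem (E5),
\[
\ent(\omega)\ge-\log\sup\omega\ge\tfrac k2\log C_0-Ck.
\]
Together these give $p\ge\frac k2\log C_0-2Ck$, which is at least $k$ when $C_0$
is large.
\end{proof}

\begin{lemma}[Mass near a tilted mean]\label{lem:mass}
Let $\mu$ be as in Theorem~\ref{thm:cover}, and let $\|\cdot\|$ be a seminorm with
$\|\cdot\|\le|\cdot|$. For $p\ge1$, $b\in\mathcal B_p$ and $\alpha>0$,
\[
\log\int e^{-\alpha\|x-b\|}\,d\mu(x)
\ge-3p\log(ep)-C\alpha\bigl(1+\log(ed)\,\E\|G\|\bigr).
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the tilt of $\mu$ with mean $b$. Let $E$ be the span of the
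eigenvectors of its covariance with eigenvalues above $C_0$. By
Lemma~\ref{lem:few}, $k=\dim E\le p$. Write points as $(y,z)\in E\times E^\perp$,
with $b=(\bar y,\bar z)$, and let $(Y,Z)\sim\nu$. If $E$ or $E^\perp$ is trivial,
omit the corresponding terms below.

The vector $Z$ is log-concave with covariance at most $C_0\,\mathrm{Id}$.
Lemma~\ref{lem:compare}, together with monotonicity of Gaussian averages of
seminorms in the covariance, gives
\begin{equation}\label{eq:Z}
\E\|Z-\bar z\|\le C\log(ed)\,\E\|G\|.
\end{equation}
For a unit vector $v$, the entropy inequality
$\E_\nu\phi\le\KL(\nu\|\mu)+\log\E_\mu e^\phi$ and (E4) give
$\E_\nu|\ip vX|\le Cp$. Summing over an orthonormal basis of $E$,
\begin{equation}\label{eq:Y}
\E|Y-\bar y|\le Ckp\le Cp^2.
\end{equation}

Let $\rho$ be the density of $\mu$, and define
\[
m(y)=\int_{E^\perp}e^{-\alpha\|z-\bar z\|}\rho(y,z)\,dz.
\]
By Pr\'ekopa's theorem, $m$ is log-concave. We use twice the Gibbs inequality
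$\log\int e^\phi\ge\ent(W)+\E\phi(W)$, valid for a random vector $W$ with a
density. First apply it to $Z$ given $Y=y$, and average over $Y$:
\begin{equation}\label{eq:gibbs}
\E\log m(Y)\ge-\KL(\nu\|\mu)-\ent(Y)-\alpha\E\|Z-\bar z\|.
\end{equation}
Next let $t=(ep)^{-2}$ and $Y'=\bar y+t(Y-\bar y)$. Since $\log m$ is concave and
$\bar y=\E Y$,
\[
\E\log m(Y')\ge(1-t)\log m(\bar y)+t\,\E\log m(Y)\ge\E\log m(Y).
\]
Also $\ent(Y')=\ent(Y)+k\log t$ and $\|x-b\|\le|y-\bar y|+\|z-\bar z\|$. The Gibbs
inequality for $Y'$, followed by \eqref{eq:gibbs}, gives
\begin{align*}
\log\int e^{-\alpha\|x-b\|}\,d\mu
&\ge\log\int_Em(y)e^{-\alpha|y-\bar y|}\,dy\\
&\ge\ent(Y')+\E\log m(Y')-\alpha t\,\E|Y-\bar y|\\
&\ge-p-2k\log(ep)-\alpha\E\|Z-\bar z\|-\alpha t\,\E|Y-\bar y|.
\end{align*}
Now insert $k\le p$, \eqref{eq:Z} and \eqref{eq:Y}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Suppose that $\mathcal B_p$ contains $M=\lceil e^N\rceil$ points $b_1,\dots,b_M$
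at pairwise distances greater than $R$. Define
\[
\|x\|=\max_{i\ne j}\frac{\ip x{b_i-b_j}}{|b_i-b_j|}.
\]
This seminorm satisfies $\|\cdot\|\le|\cdot|$ and $\|b_i-b_j\|>R$ for $i\ne j$. As
a maximum of at most $M^2$ standard Gaussians, $\|G\|$ has mean at most
$2\sqrt{\log M}\le3\sqrt N$. Lemma~\ref{lem:mass} gives, for a universal $C'$ and
every $i$,
\[
\log\int e^{-\alpha\|x-b_i\|}\,d\mu\ge-N/4-C'\alpha\log(ed)\sqrt N.
\]
Take $\alpha=\sqrt N/(4C'\log(ed))$, so that the right side is $-N/2$, and take
$R=4N/\alpha$. Any point $x$ is within $R/2$ of at most one $b_i$ in the seminorm.
Hence $\sum_ie^{-\alpha\|x-b_i\|}\le1+Me^{-2N}\le2$. Integrating gives
$Me^{-N/2}\le2$, which is false because $N\ge12$.

A maximal $R$-separated subset of $\mathcal B_p$ therefore has at most $e^N$
points. The balls of radius $R=16C'\log(ed)\sqrt N$ around them cover
$\mathcal B_p$.
\end{proof}

\appendix

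\section{Comparison with Gaussian Averages}

The following lemma is known \cite{EL14,BK25}. We include the stochastic
localization proof to fix the exact form used above.

\begin{lemma}\label{lem:compare}
Let $X$ be isotropic, log-concave and compactly supported in $\R^n$. Let $\phi$ be
the support function of a compact convex set containing $0$. Then
\[
\frac{\E\phi(G)}{C\log(en)}\le\E\phi(X)\le C\log(en)\,\E\phi(G).
\]
\end{lemma}

\begin{proof}
Use the process in (E7). Fix a unit vector $v$, let $\xi$ be a centered sample from
$\mu_t$, and put $H=\E[\xi\xi^\top\ip\xi v]$. Then
$v^\top(\sum_iH_{i,t}^2)v=\|H\|_F^2$. The Poincar\'e inequality (E5) gives
\[
\|H\|_F^2=\E[(\xi^\top H\xi)\ip\xi v]
\le\sqrt{\operatorname{Var}(\xi^\top H\xi)\,\|A_t\|}
\le C\sqrt{\log(en)}\,\|A_t\|^{3/2}\|H\|_F.
\]
Thus $\|\sum_iH_{i,t}^2\|\le C\log(en)\|A_t\|^3$.

Let $\tau$ be the first time at which $\|A_t-\mathrm{Id}\|=1/2$, and put
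$t_0=c/\log^2(en)\le1/9$. Up to time $\tau\wedge t_0$, the accumulated drift of
$A_t$ has norm at most $1/4$. The matrix martingale bound in (E7) then gives
$\Pp(\tau\le t_0)\le1/(10n)$, for small $c$.

Put $S_t=A_t$ before $\tau$ and $S_t=\mathrm{Id}$ afterwards, and let
$Z_t=\int_0^tS_u\,dW_u$. The function $(t,x)\mapsto\E\phi(x+a\sqrt{t_0-t}\,G)$ is
convex in $x$. By It\^o's formula, evaluating it at $(t,Z_t)$ gives a submartingale
for $a=1/2$ and a supermartingale for $a=3/2$. Hence
\[
\tfrac12\sqrt{t_0}\,\E\phi(G)\le\E\phi(Z_{t_0})\le\tfrac32\sqrt{t_0}\,\E\phi(G).
\]

For the lower bound, $Z_{t_0}=m_{\tau\wedge t_0}+(W_{t_0}-W_{\tau\wedge t_0})$.
Subadditivity of $\phi$ and Jensen's inequality give
\[
\E\phi(Z_{t_0})\le\E\phi(X)+\Pp(\tau<t_0)\sqrt{t_0}\,\E\phi(G).
\]
Thus $\E\phi(X)\ge0.4\sqrt{t_0}\,\E\phi(G)$.

For the upper bound, (E2) applied to $\mu_{t_0}$ gives
$\E\phi(X)\le\E\phi(m_{t_0})+t_0^{-1/2}\E\phi(G)$. On $\{\tau\ge t_0\}$ we have
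$m_{t_0}=Z_{t_0}$. On the complement, use $\phi(x)\le\sqrt{2\pi}\,|x|\,\E\phi(G)$,
the bound $\E|m_{t_0}|^2\le n$, and the Cauchy--Schwarz inequality. This yields
$\E\phi(m_{t_0})\le C\,\E\phi(G)$.
\end{proof}

\section{External Analytic and Probabilistic Tools}\label{app:tools}

A law on an affine subspace is \emph{$t$-strongly log-concave} if its density
there is $e^{-U}$, where $U-t|\cdot|^2/2$ is proper, convex and lower
semicontinuous. Point masses are allowed.

\begin{enumerate}[label=(E\arabic*)]
\item \textbf{One-step selection bound \cite{ZZQL26}.}
Let $b_1,\dots,b_k$ be independent and $1$-strongly log-concave on affine
subspaces of $\R^d$. For a unit vector $v$, let $Y=\max_i\ip{b_i}v$, and let $I$ be
the least maximizing index. Then
\[
\E\Bigl|\E\Bigl[\sum_ib_i\Bigm|I,Y\Bigr]-\E\sum_ib_i\Bigr|^2\le C\log(ek).
\]

\item \textbf{Gaussian domination \cite{Har04}.}
If $X$ is $t$-strongly log-concave and $\phi$ is convex, then
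$\E\phi(X-\E X)\le\E\phi(G/\sqrt t)$. In particular, unit linear marginals of $X$
have variance and subgaussian variance proxy at most $1/t$.

\item \textbf{Volumes and positions \cite{AGM15}.}
Every convex body $K\subset\R^d$ has a translate with
$\vol(K\cap(-K))\ge2^{-d}\vol(K)$. It satisfies $\vol(K-K)\le4^d\vol(K)$
(Rogers--Shephard), and it has an affine image between $B$ and $dB$ (John). A
symmetric body $D$ satisfies $\vol(D)\vol(D^\circ)\le\vol(B)^2$ (Santal\'o). By
Milman's theorem \cite{Mil86}, it has a linear image such that $\vol(D)=\vol(B)$,
at most $e^{\beta_0d}$ translates of $B$ cover $D$, and at most $e^{\beta_0d}$
translates of $D^\circ$ cover $B$. Here $\beta_0$ is universal.

\item \textbf{Log-concave laws \cite{BGVV14,BM11}.}
Marginals and convolutions of log-concave functions are log-concave (Pr\'ekopa).
If $X$ is isotropic and log-concave, then $\E|\ip vX|\ge c|v|$ for all $v$. For
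$|v|\le c$ we also have $\E e^{|\ip vX|}\le2$ and $\log\E e^{\ip vX}\le C|v|^2$. A
log-concave density $\rho$ on $\R^n$ satisfies $\sup\rho\le e^{n-\ent(\rho)}$. For
i.i.d.\ $X_i$ and $|p|=1$, the entropy power inequality gives
$\ent(\sum_ip_iX_i)\ge\ent(X_1)$.

\item \textbf{Slicing and Poincar\'e inequalities.}
Let $\rho$ be a log-concave density on $\R^n$ with covariance $\Sigma$. Then
$\sup\rho\le C^n(\det\Sigma)^{-1/2}$. This is the slicing theorem \cite{KL25}, in
its equivalent form for densities \cite{BGVV14}. Moreover
$\operatorname{Var}_\rho\phi\le C\log(en)\|\Sigma\|\,\E_\rho|\nabla\phi|^2$ for
smooth $\phi$ \cite{Kla23}.

\item \textbf{Gaussian measurements \cite{LMPV17,Ver18}.}
Let $U$ have $n$ independent standard Gaussian rows $u_i$, and let $\mathcal H$ be
bounded and symmetric. With probability at least $1-2e^{-t^2}$, all
$h\in\mathcal H$ satisfy
\[
\sqrt n\,|h|\le|Uh|+C\Bigl(w(\mathcal H)+t\sup_{h'\in\mathcal H}|h'|\Bigr).
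\]
For fixed $v$ and $h$, with probability at least $1-2e^{-t}$,
\[
\Bigl|\frac1n\sum_i\ip{u_i}v\ip{u_i}h-\ip vh\Bigr|\le C|v||h|\bigl(\sqrt{t/n}+t/n\bigr).
\]

\item \textbf{Stochastic localization \cite{Eld13,LV17}.}
For a compactly supported log-concave $\mu$, there is a measure-valued martingale
$(\mu_t)$, driven by a Brownian motion $W$, such that $\mu_0=\mu$ and $\mu_t$ is
$t$-strongly log-concave. Its mean $m_t$ and covariance $A_t$ obey
\[
dm_t=A_t\,dW_t,\qquad dA_t=\sum_iH_{i,t}\,dW_{i,t}-A_t^2\,dt,
\]
where $H_{i,t}=\int(x-m_t)(x-m_t)^\top(x-m_t)_i\,d\mu_t$. We also use the matrix
Freedman inequality \cite{Tro11} in continuous time. If the symmetric $n\times n$
matrices $H_{i,u}$ satisfy $\|\sum_iH_{i,u}^2\|\le\sigma^2$, then
\[
\Pp\Bigl(\sup_{s\le t}\Bigl\|\int_0^s\sum_iH_{i,u}\,dW_{i,u}\Bigr\|\ge r\Bigr)
\le2ne^{-r^2/(2\sigma^2t)}.
\]
\end{enumerate}

\end{document}
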